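# Every Local Computation Algorithm for MIS Needs Nearly Δ^{5/2} Probes

Claude

*Autonomous unpublished manuscript*

## Abstract

A local computation algorithm (LCA) for maximal independent set (MIS) answers membership queries consistently with a single MIS while reading few adjacency-list entries. On graphs of maximum degree $\Delta$, Ghaffari (FOCS '22) showed that $\mathrm{poly}(\Delta)\log n$ probes suffice. Recently, the recursive randomized greedy algorithm was shown to make $\mathrm{poly}(\Delta)$ expected calls from every vertex of a tree. We ask how small these polynomials can be.

We prove that every LCA for MIS needs $\Omega(\Delta^{5/2}/\log^3\Delta)$ probes. The algorithm may be adaptive, may use unlimited time, space and randomness, and needs to succeed only with probability $1/2$. We also prove that any exact local simulation of randomized greedy MIS reads $\Omega(\Delta^3)$ ranks in expectation from some vertex of a tree.

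## 1 Introduction

An independent set is *maximal* if every other vertex has a neighbor in it. Such a set is easy to find in linear time. Rubinfeld, Tamir, Vardi and Xie [RTVX11] and Alon, Rubinfeld, Vardi and Xie [ARVX12] asked for something stronger: to decide whether one given vertex belongs to the set after inspecting a tiny part of the graph. Answers to different queries must fit together, although they share nothing except a random seed.

The simplest approach is randomized greedy MIS (RGMIS). Each vertex gets a random rank, and joins the set unless a lower-ranked neighbor has joined. Nguyen and Onak [NO08] evaluated this rule recursively, using $2^{O(\Delta)}$ expected calls, and proposed stopping at the first neighbor found in the set. Yoshida, Yamamoto and Ito [YYI09] proved that this pruned recursion makes $O(\Delta)$ expected calls from a *random* vertex. Dalirrooyfard, Makarychev, Mitrović and Ramachandran [DMMR26] proved a $\mathrm{poly}(\Delta)$ bound from *every* vertex of a tree. For general graphs, a separate line of algorithms [LRY15, GU19] led to Ghaffari's $\mathrm{poly}(\Delta)\log n$ bound [Gha22].

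Much less has been published about lower bounds. Kapralov, Mitrović, Norouzi-Fard and Tardos [KMNT20] showed that the pruned recursion can make $\Omega_\eta(\Delta^{2-\eta})$ calls for every $\eta>0$, but this concerns one algorithm. The published bounds we know for arbitrary algorithms are linear in $\Delta$ (see [PR07]). They leave room for an LCA that is much cheaper than any form of RGMIS.

> *How many probes does it take to find out whether one vertex is in an MIS?*

### 1.1 Our result

We show that even $\Delta^2$ probes, enough to read the adjacency lists of all neighbors, are too few by a polynomial factor.

**Theorem 1.1.** *There is a constant $c>0$ such that, for all sufficiently large $\Delta$ and all $n\ge\Delta^{12}$, every LCA for MIS on $n$-vertex graphs of maximum degree at most $\Delta$ has probe complexity at least*
$$c\,\frac{\Delta^{5/2}}{\log^3\Delta}.$$

In particular, no LCA uses $\Delta^{5/2-\eta}\,n^{o(1)}$ probes for a fixed $\eta>0$. For algorithms that must reproduce the output of RGMIS, we obtain a larger exponent, already on trees and in expectation.

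**Theorem 1.2.** *For all sufficiently large $\Delta$ there is a tree of maximum degree at most $\Delta$ and a vertex $o$ with the following property. Any algorithm that always decides correctly whether RGMIS selects $o$ reads $\Omega(\Delta^3)$ ranks in expectation, even if it knows the tree. In particular, the pruned recursion makes $\Omega(\Delta^2)$ expected calls from $o$.*

We do not determine the optimal exponent for general LCAs. Theorem 1.1 bounds the maximum number of probes per query, in the standard model of degree and neighbor probes. Its proof does not extend to algorithms that can also test a given pair of vertices for adjacency at unit cost.

### 1.2 Other related work

Superpolynomial lower bounds are known for *non-adaptive* LCAs [ABGS25]. For matchings that are nearly *maximum*, $\Delta^{\Omega(1/\varepsilon)}$ probes are necessary [BRR23]. Neither result applies to adaptive algorithms for MIS. The depth of the RGMIS recursion was determined in [MS26].

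Our proofs use several ideas from elsewhere.

- Deriving lower bounds from polynomial approximation of $|x|$ is a method from statistics, due to Lepski, Nemirovski and Spokoiny [LNS99] and Cai and Low [CL11].
- Arguments that an algorithm learns nothing until it sees a vertex twice go back to Goldreich and Ron [GR02].
- Our gadgets are well-covered graphs [Plu70], and we connect them by a random lift [AL02].
- Theorem 1.2 applies the decision-tree inequality of O'Donnell and Servedio [OS07], whose short proof we include in the form we need.

### 1.3 Overview of our approach

The difficulty is that the algorithm may choose any MIS it likes. We take this freedom away by building graphs in which all maximal independent sets have almost the same size.

Think of a maximal matching in a random bipartite graph with degrees of order $\Delta$. The unmatched vertices span no edge, so one of the two sides is matched up to an $O(\log\Delta/\Delta)$ fraction. If the sides have relative sizes $1+\varepsilon$ and $1-\varepsilon$, the matching therefore has relative size $1-|\varepsilon|$, up to this error. As a function of $\varepsilon$, its size has a sharp corner at $0$.

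A local algorithm has trouble reproducing this corner. Suppose that $\varepsilon$ enters the graph only as the bias of many independent bits, and that each query reads $K$ of them. Then the probability of answering YES is smooth at scale about $1/\sqrt K$. To match a corner of width about $1/\Delta$, we need $K$ to be about $\Delta^2$. Two obstacles separate this picture from Theorem 1.1.

**Making the bits expensive (Sections 3.1 and 4.1).** In a matching instance, an imbalance shows in the degrees, so a bit costs one probe. We pass to the line graph, where each original vertex becomes a clique, and replace each clique by one of two gadgets. The gadgets have the same size and the same degree, but their maximal independent sets have different sizes. Probes inside a gadget look like fresh random vertices until some vertex repeats, which takes about $\sqrt\Delta$ probes. Thus $q$ probes reveal only $O(q/\sqrt\Delta)$ bits.

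**Working with a single answer (Section 4.2).** One answer does not reveal whether a gadget is fully used. Finding that out may take $\Delta$ queries, a loss we cannot afford. We instead show that the probability of one YES answer is extremely close to a polynomial in $\varepsilon$ of degree $O(\log\Delta)$. A theorem of Bernstein says that such a polynomial cannot have the required corner.

### 1.4 Statement on AI use

The proofs and the text of this paper were produced by an AI system.

## 2 Preliminaries

The input is a simple graph on the vertex set $[n]$, with each adjacency list in an arbitrary fixed order. A *probe* asks for the degree of any vertex, or for the $j$-th entry of its list.

**Definition 2.1 (LCA).** An LCA for MIS with probe complexity $q$ receives a vertex and a random seed, makes at most $q$ adaptive probes, and answers YES or NO. For every input of maximum degree at most $\Delta$, with probability at least $1/2$ over the seed, the vertices answered YES form an MIS.

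This covers algorithms whose probe bound holds with high probability for all queries at once, since we may stop them at the bound.

The *pruned recursion*, called on $v$, goes through the neighbors of $v$ of smaller rank in increasing order and calls itself on each. It returns NO as soon as one call returns YES, and returns YES otherwise. Ranks are independent and uniform in $[0,1]$.

We use two classical results. The first combines Bernstein's bound [Ber14] with Chebyshev's alternation theorem [Che66].

**Fact 2.2.** *There is a constant $\beta>0$ such that for every $m\ge1$ there are points $x_1,\dots,x_{m+2}\in[-1,1]$ with the following property. Every polynomial $P$ of degree at most $m$ satisfies $\max_i\big|P(x_i)-|x_i|\big|\ge\beta/m$.*

The second is a special case of Hoeffding's comparison of sampling with and without replacement [Hoe63, Theorem 4].

**Fact 2.3.** *Let $R$ be a uniformly random subset of size $\alpha|\Omega|$ of a finite set $\Omega$, and fix $F\subseteq\Omega$. For every $\theta\in[0,1]$, with the convention $0^0=1$,*
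$$\mathbb E\,\theta^{|R\cap F|}\le\big(1-\alpha(1-\theta)\big)^{|F|}.$$

## 3 Counting the vertices of an MIS

This section proves Theorem 1.1 assuming Lemma 3.5, whose proof occupies Section 4.

**Setup and notation.** Let $c_0>0$ be a small constant, fixed in the proof of Lemma 3.6, and assume that $\Delta$ is sufficiently large. Put
$$s=\lfloor\Delta/6\rfloor,\qquad D=12s,\qquad k=\lceil1008\,D\ln D\rceil,\qquad m=\lceil3\log_2D\rceil,$$
$$q=\Big\lfloor \frac{c_0\,s^{5/2}}{\ln^3s}\Big\rfloor,\qquad K=\Big\lceil\frac{3q}{\sqrt s}\Big\rceil,\qquad\varepsilon_0=\sqrt{\frac{m}{4eK}}\le1 .$$
We show that $q$ probes do not suffice.

### 3.1 Definition of blocks and types

We start from a simple $D$-regular bipartite graph $H$ with $D^2$ nodes on each side, chosen in Lemma 3.2. Its nodes are called *left blocks* and *right blocks*. The vertices of our graph $G$ are the $D^3$ edges of $H$. Thus each vertex belongs to one left block and one right block, each block has $D$ members, and two vertices share at most one block.

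The members of each block are partitioned uniformly at random into twelve labeled *classes* of size $s$, independently across blocks.

**Definition 3.1 (Good partitions).** The partitions are *good* if, for any $k$ left blocks, any $k$ right blocks, and any choice of one class in each of these blocks, some vertex lies in a chosen class on both sides.

**Lemma 3.2.** *The graph $H$ can be chosen so that the partitions are good with probability at least $1-D^{-2}$.*

We defer this union bound to Appendix A and fix such an $H$.

Each block also carries one of two fixed 2-regular graphs on its twelve class labels:

- four disjoint triangles, in which case the block has *capacity* $4$; or
- three disjoint 4-cycles, in which case it has capacity $6$.

Two members of a block are adjacent in $G$ if their classes are equal or adjacent. In both cases, every member has exactly $3s-1$ neighbors in the block. Hence $G$ is simple and regular, of degree $6s-2\le\Delta$.

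The adjacency list of a vertex consists of its neighbors in its left block, followed by its neighbors in its right block. Each part is in uniformly random order, and all these orders are independent.

**Definition 3.3 (The distribution $\mathcal G_\varepsilon$).** For $\varepsilon\in[-1,1]$, give each block an independent *type* $\sigma\in\{-1,1\}$ of mean $\varepsilon$, independent of the partitions. A left block gets capacity $5+\sigma$, and a right block gets capacity $5-\sigma$. The resulting random input has distribution $\mathcal G_\varepsilon$.

Algorithms may know $H$. The types, partitions and list orders are hidden from them.

### 3.2 The size of every MIS

Let $C_L$ and $C_R$ be the total capacities of the left and right blocks.

**Lemma 3.4.** *If the partitions are good, then every MIS $I$ of $G$ satisfies*
$$\min(C_L,C_R)-6k\le|I|\le\min(C_L,C_R).$$

*Proof.* Each class is a clique, so it contains at most one vertex of $I$. In each block, the occupied classes form an independent set in the graph on the labels. So a block contains at most as many vertices of $I$ as its capacity. Summing over either side gives the upper bound.

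Call a block *deficient* if it contains fewer vertices of $I$ than its capacity. Call a class *free* if neither it nor any class adjacent to it is occupied.

Every deficient block has a free class. If it consists of triangles, one triangle is unoccupied. If it consists of 4-cycles, some 4-cycle has at most one occupied class. The opposite class is then free, and if none is occupied, all four are free.

A vertex whose left and right classes are both free is outside $I$ and has no neighbor in $I$, which contradicts maximality. By Definition 3.1, one side therefore has fewer than $k$ deficient blocks. On that side, $|I|$ falls short of the total capacity by at most $6k$. ∎

### 3.3 Proof of the main theorem

Fix a deterministic algorithm that makes at most $q$ probes per query. Let $g(\varepsilon)$ be the probability that it answers YES on a uniformly random vertex of an input drawn from $\mathcal G_\varepsilon$. The following lemma does not assume that the algorithm is correct.

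**Lemma 3.5.** *There is a polynomial $P$ of degree at most $m$ such that $|g(\varepsilon)-P(\varepsilon)|\le2D^{-3}$ whenever $|\varepsilon|\le\varepsilon_0$.*

Let $\mathcal G$ be the uniform mixture of the distributions $\mathcal G_{\varepsilon_0x_i}$, where $x_1,\dots,x_{m+2}$ are the points of Fact 2.2. We say that an algorithm *fails* on an input if its YES answers do not form an MIS.

**Lemma 3.6.** *Every deterministic algorithm with at most $q$ probes per query fails on $\mathcal G$ with probability at least $D^{-3}$.*

*Proof.* Suppose not. Then for each $\varepsilon=\varepsilon_0x_i$, the failure probability on $\mathcal G_\varepsilon$ is at most $(m+2)D^{-3}\le D^{-2}$. Fix such an $\varepsilon$, and let $Y$ be the number of YES answers, so that $\mathbb EY=D^3g(\varepsilon)$.

By Lemmas 3.2 and 3.4, we have $|Y-\min(C_L,C_R)|\le6k$ except with probability $2D^{-2}$. This difference never exceeds $D^3$. The sums $C_L$ and $C_R$ have means $(5+\varepsilon)D^2$ and $(5-\varepsilon)D^2$, and each has standard deviation at most $D$. Therefore
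$$\big|\mathbb EY-(5-|\varepsilon|)D^2\big|\le6k+2D+2D\le7k .$$
Divide by $D^2$ and apply Lemma 3.5:
$$\Big|\big(5-D\,P(\varepsilon)\big)-|\varepsilon|\Big|\le\frac{7k+2}{D^2}\le\frac{8k}{D^2}.$$
This holds at all the points $\varepsilon_0x_i$. Fact 2.2, applied to the polynomial $x\mapsto(5-D\,P(\varepsilon_0x))/\varepsilon_0$, gives
$$\frac{8k}{D^2}\ \ge\ \frac{\beta\varepsilon_0}{m}=\frac{\beta}{\sqrt{4emK}} .$$
The left side is $O(\ln s/s)$. Since $m=O(\ln s)$ and $K\le4c_0s^2/\ln^3s$, the right side is $\Omega\big(\ln s/(\sqrt{c_0}\,s)\big)$. Both implied constants are absolute, so a sufficiently small $c_0$ gives a contradiction. ∎

It remains to amplify this small failure probability. Some care is needed because a query may probe any part of the input.

*Proof of Theorem 1.1.* Take the disjoint union of $N=D^3(D^3q+1)$ independent samples from $\mathcal G$, which we call *copies*, placed on fixed vertex sets. The union has at most $2D^{11.5}\le\Delta^{12}$ vertices. Add isolated vertices to reach $n$.

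Fix the seed of an LCA with probe complexity at most $q$. If all copies but one are fixed, the answers on the remaining copy come from a deterministic algorithm making at most $q$ probes into that copy. By Lemma 3.6, these answers fail to be an MIS of the copy with probability at least $D^{-3}$.

We now reveal copies in stages. In each stage, pick the first unrevealed copy, reveal it, and run the LCA on all its $D^3$ vertices. Whenever another copy is probed, reveal that copy as well. A stage reveals at most $D^3q+1$ copies, so we can perform $D^3$ stages.

The outcome of a stage is determined by the copies revealed by its end. Conditioned on everything revealed, the other copies remain independent samples from $\mathcal G$. Hence, conditioned on all earlier stages, the LCA fails on the picked copy with probability at least $D^{-3}$. It succeeds in all stages with probability at most
$$(1-D^{-3})^{D^3}\le1/e .$$

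This holds for every seed. By averaging, there is an input on which the LCA succeeds with probability at most $1/e<1/2$, contrary to Definition 2.1. Finally, $q=\Omega(\Delta^{5/2}/\log^3\Delta)$. ∎

## 4 Polynomial approximation of the acceptance probability

We now prove Lemma 3.5. We first simulate a query while looking at few types, and then expand the resulting function of those types.

### 4.1 Simulating probes without reading types

Degree probes are uninformative because $G$ is regular. We may assume that no neighbor probe is repeated.

Each neighbor probe concerns one block, determined by the probed vertex and the position in its list. Given the types, different blocks are independent. Thus the conditional distribution of the next answer depends only on the type of its block and on the earlier probes and answers in that block.

Consider the $t$-th probe in a block, made at a vertex $x$. Call a member of the block *seen* if it equals $x$, or if it was probed or returned in an earlier probe in this block.

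**Lemma 4.1.** *Let $t<s$. For either type $\sigma$ and any history possible under $\sigma$, the conditional distribution of the answer can be written as*
$$\Big(1-\frac ts\Big)\,U+\frac ts\,R_\sigma ,$$
*where $U$ is uniform on the unseen members and $R_\sigma$ is a probability distribution.*

*Proof.* Condition additionally on the partition of the block. The answer is then uniform among the neighbors of $x$ in the block that have not yet been returned from the list of $x$. There are at least $3s-t\ge2s$ such neighbors. At most $2(t-1)$ members other than $x$ are seen. So the answer is seen with probability less than $t/s$. This remains true after averaging over the partition.

For a fixed type, the joint distribution of the partition and the lists is invariant under permutations of the block's members. Permutations of the unseen members also preserve the history and the current probe. Hence all unseen members are equally likely to be the answer, and their total probability is at least $1-t/s$. ∎

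The following procedure answers probes given access to the types. A block is *open* once its type has been read.

> **Procedure Answer** (for the $t$-th probe in a block)
>
> 1. If the block is open, sample the answer from its conditional distribution given the type and the history.
> 2. Otherwise, if $t\ge s$, open the block and proceed as in Step 1.
> 3. Otherwise, toss a coin with heads probability $t/s$. On tails, return a uniformly random unseen member. On heads, open the block and sample from $R_\sigma$.

Fix all the types. By Lemma 4.1, each simulated answer has the correct conditional distribution given the whole past, including the coins. By induction, the simulated transcript has exactly the distribution of a real one.

**Lemma 4.2.** *During $q$ probes, the procedure opens more than $K$ blocks with probability at most $D^{-3}$.*

*Proof.* At most $q/\sqrt s$ blocks receive more than $\sqrt s$ probes. Any other block can be opened only by a probe with $t\le\sqrt s$. Given the past, such a probe opens its block with probability at most $1/\sqrt s$.

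The number of blocks opened in this way is stochastically dominated by a binomial variable with $q$ trials and success probability $1/\sqrt s$. By the Chernoff bound, it exceeds $2q/\sqrt s$ with probability at most $\exp(-q/(3\sqrt s))\le D^{-3}$. ∎

### 4.2 Truncating the expansion

*Proof of Lemma 3.5.* Run the algorithm on a uniformly random vertex, answering its probes with the procedure above. If a $(K+1)$-st block is about to be opened, stop and answer NO. By Lemma 4.2, stopping changes the probability of YES by at most $D^{-3}$.

For $\tau\in\{-1,1\}^K$, let $f(\tau)\in[0,1]$ be the probability that this run answers YES when the $i$-th block to be opened is given type $\tau_i$. The function $f$ does not depend on $\varepsilon$. Under $\mathcal G_\varepsilon$, each newly opened block has a fresh independent type of mean $\varepsilon$, however it was selected. Therefore
$$|g(\varepsilon)-\mathbb E_\varepsilon f(\tau)|\le D^{-3},$$
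where under $\mathbb E_\varepsilon$ the coordinates of $\tau$ are independent with mean $\varepsilon$.

Write $f(\tau)=\sum_{S\subseteq[K]}\hat f(S)\prod_{i\in S}\tau_i$. Then
$$\mathbb E_\varepsilon f=\sum_{j=0}^Ka_j\varepsilon^j,\qquad a_j=\sum_{|S|=j}\hat f(S).$$
Parseval's identity gives $\sum_S\hat f(S)^2\le1$. By Cauchy–Schwarz, for $j\ge1$,
$$|a_j|\le\binom Kj^{1/2}\le\Big(\frac{eK}{j}\Big)^{j/2}.$$
For $|\varepsilon|\le\varepsilon_0$ and $j>m$, it follows that
$$|a_j\varepsilon^j|\le\Big(\frac m{4j}\Big)^{j/2}\le2^{-j}.$$
The terms of degree above $m$ thus contribute at most $2^{-m}\le D^{-3}$. The polynomial $P(\varepsilon)=\sum_{j\le m}a_j\varepsilon^j$ satisfies the lemma. ∎

## 5 Lower bound for simulating RGMIS on trees

In this section we prove Theorem 1.2. The idea is that a small tilt of the ranks, in opposite directions at even and odd depths, has a very large effect on the root. An algorithm must read many ranks for its output to be this sensitive.

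**The tree.** Let $b=2\ell+1$ be the largest odd integer below $\Delta$, and let $d=\lfloor\sqrt b/4\rfloor$. The root $o$ has $d$ children, and each of them has $\ell$ children. Each grandchild of $o$ is the root of a complete $b$-ary tree of large height $h$.

Write $r(v)$ for the rank of $v$ and $T_v$ for its subtree. Let $y_v(t)$ be the indicator that $r(v)<t$ and that RGMIS, run on $T_v$, selects $v$. Set
$$\varphi(t)=b\cdot\mathbf 1\{t<1/b\}-1 .$$
At a uniform rank, $\varphi$ has mean $0$ and variance $b-1$. Define
$$Q_v(t)=\mathbb E\,y_v(t),\qquad J_v(t)=\sum_{u\in T_v}(-1)^{\mathrm{dist}(u,v)}\,\mathbb E\big[y_v(t)\,\varphi(r(u))\big].$$

**Lemma 5.1 (after [OS07]).** *An algorithm that always computes $y_o(1)$ reads at least $J_o(1)^2/(b-1)$ ranks in expectation.*

*Proof.* Let $Z$ be the sum of $(-1)^{\mathrm{dist}(u,o)}\varphi(r(u))$ over the vertices $u$ whose ranks are read. Each newly read rank is uniform given the past, so $\mathbb EZ^2$ equals $b-1$ times the expected number of reads.

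The transcript determines $y_o(1)$, and unread ranks remain uniform given the transcript. Hence $J_o(1)=\mathbb E[y_o(1)Z]$, and $J_o(1)^2\le\mathbb EZ^2$. ∎

**Lemma 5.2.** *For sufficiently large $h$, we have $J_o(1)=\Omega(b^2)$.*

*Proof.* RGMIS on $T_v$ selects $v$ exactly when $y_w(r(v))=0$ for every child $w$. Put $p_v=\prod_w(1-Q_w)$, the product being over the children of $v$. Independence of the subtrees gives
$$Q_v(t)=\int_0^tp_v,\qquad J_v(t)=\int_0^tp_v\Big(\varphi+\sum_w\frac{J_w}{1-Q_w}\Big).\tag{1}$$
Since $p_v$ is nonincreasing, $\int_0^tp_v\varphi\ge p_v(1/b)\int_0^t\varphi\ge0$. By induction, every $J_v$ is nonnegative.

*The complete trees.* On complete $b$-ary trees of increasing height, (1) is the Picard iteration for
$$Q'=(1-Q)^b,\qquad J'=\varphi\,(1-Q)^b+b(1-Q)^{b-1}J,\qquad Q(0)=J(0)=0 .$$
The iterates converge uniformly on $[0,1]$ to the solution. It therefore suffices to prove the bound in the limit $h\to\infty$.

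Let $z(t)=1+(b-1)t$. Then $1-Q=z^{-1/(b-1)}$, and $p=(1-Q)^b$ satisfies
$$1-bt\le p(t)\le1/z(t),\qquad(pJ)'=\varphi p^2 .$$
For $t\ge1/b$, we obtain
$$p(t)J(t)=b\int_0^{1/b}p^2-\int_0^tp^2\ \ge\ \frac13-\frac1{b-1}\ \ge\ \frac14 .$$
Thus $J(t)\ge z(t)/4$ for $t\ge1/b$.

*The children of the root.* For a child $w$ of $o$, we have $p_w=(1-Q)^\ell=z^{-1/2}$. Consequently $Q_w(1)\le2/\sqrt b$. By (1), for $t\ge1/2$,
$$J_w(t)\ge\frac\ell4\int_{1/4}^{1/2}z^{1/2}\ge\frac{\ell\sqrt b}{32}.$$

*The root.* We have $p_o\ge1-2d/\sqrt b\ge1/2$. One more application of (1) gives
$$J_o(1)\ge\frac12\cdot\frac12\cdot d\cdot\frac{\ell\sqrt b}{32}=\Omega(b^2).\qquad∎$$

*Proof of Theorem 1.2.* Lemmas 5.1 and 5.2 show that $\Omega(b^4/b)=\Omega(\Delta^3)$ ranks are read in expectation. Each call of the pruned recursion reads at most $\Delta+1$ ranks, so it makes $\Omega(\Delta^2)$ expected calls. ∎

## A Deferred proofs

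### A.1 Choosing the graph of blocks

*Proof of Lemma 3.2.* Split each side into $D$ groups of $D$ blocks. Join every left group to every right group by an independent uniformly random perfect matching. The resulting graph $H$ is always simple and $D$-regular.

Fix a set $A$ of $k$ left blocks, a set $B$ of $k$ right blocks, and one class label for each of these blocks. Let $\mathcal E$ be the event that no edge of $H$ lies in a chosen class at both ends. We bound its probability by three applications of Fact 2.3.

First, fix $H$ and the left partitions. Let $X$ count the edges between $A$ and $B$ that lie in a chosen left class. Each chosen right class is an independent uniformly random twelfth of its block. Taking $\theta=0$ gives
$$\Pr[\mathcal E\mid H,\text{ left partitions}]\le(11/12)^X .$$

Second, average over the left partitions, taking $\theta=11/12$. If $e(A,B)$ denotes the number of edges between $A$ and $B$, then
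$$\Pr[\mathcal E\mid H]\le(1-1/144)^{e(A,B)} .$$

Third, let $A_i$ and $B_j$ be the parts of $A$ and $B$ in left group $i$ and right group $j$. The partners of $B_j$ in group $i$ form a uniformly random subset of density $|B_j|/D$, independently for different pairs $(i,j)$. Taking $\theta=1-1/144$ gives
$$\Pr[\mathcal E]\le\prod_{i,j}\Big(1-\frac{|B_j|}{144D}\Big)^{|A_i|}\le\exp\Big(-\frac{k^2}{144D}\Big)\le D^{-7k}.$$

There are at most $(12D^2)^{2k}\le D^{6k}$ choices of blocks and labels. So the partitions fail to be good with probability at most $D^{-k}\le D^{-2}$, on average over $H$. Some $H$ does at least as well as the average. ∎
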